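# Popa's free complementation problem and the weak FC conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa asked whether every maximal amenable subalgebra of a free group factor is freely complemented. We show that the answer is no. Every diffuse amenable tracial von Neumann algebra with separable predual embeds in every free group factor as a maximal amenable subalgebra with no free complement. We also prove Popa's weak FC conjecture: every amenable subalgebra of a free group factor is freely independent from some Haar unitary in that factor.

## 1. Introduction

All von Neumann algebras have separable predual and carry a faithful normal tracial state $\tau$. Embeddings are unital and trace-preserving unless another unit is named. We write $P\ominus D=P\cap\ker E_D$.

A subalgebra $B\subset M$ is *freely complemented* (FC) if $M=B*Q$ for some subalgebra $Q$. Popa [P83] showed that a diffuse amenable FC subalgebra is maximal amenable. He later posed two problems.

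* **The FC problem** [P21, Question 5.5], [P23]. Is every maximal amenable subalgebra, or at least every maximal amenable MASA, of $L(\mathbb F_n)$ freely complemented?
* **The weak FC conjecture** [P23] (see also [BDH, §1]). For every amenable $B\subset L(\mathbb F_n)$, some Haar unitary in $L(\mathbb F_n)$ is free from $B$.

### Previous results

Dykema [D93] showed that every diffuse amenable algebra has an FC embedding into $L(\mathbb F_n)$. The solution of the Peterson–Thom conjecture by Hayes, Belinschi–Capitaine and Bordenave–Collins implies that all maximal amenable subalgebras share the absorption and coarseness properties of FC ones; see [HJK].

Boschert, Davis and Hiatt [BDH] proved that MASAs reassembled from corners of the generator MASAs are FC. Using [BDIP], they solved a nonseparable version of the FC problem affirmatively. They also verified the weak FC conjecture for the known families of maximal amenable MASAs, including the radial MASA. For general $B$, a free Haar unitary was known to exist in the ultrapower [P95].

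In 2026, Shlyakhtenko [S1] proved that the commutator MASA of $L(\mathbb F_2)$ is FC, and OpenAI [O] proved that the factors $L(\mathbb F_r)$, $1<r\le\infty$, are all isomorphic (see also [S2]). To our knowledge, both of Popa's problems have remained open.

### New results

**Theorem A.** *Let $B$ be diffuse and amenable, and let $1<r\le\infty$. There is an embedding $B\subset M=L(\mathbb F_r)$ with the following properties.*

1. *Every amenable $P\subset M$ with $P\cap B$ diffuse is contained in $B$. In particular, $B$ is maximal amenable.*
2. *There is no embedding of $M$ into a free product $B*Q$ that is the identity on $B$. In particular, $B$ is not FC in $M$, nor in any tracial algebra containing $M$.*

Taking $B=L^\infty[0,1]$ gives a MASA counterexample. Taking $B=R$ gives a hyperfinite subfactor counterexample.

**Theorem B.** *Let $N$ be Connes embeddable, for example $N=\mathbb C$, and let $M=N*L(\mathbb F_\infty)$. For every amenable $B\subset M$, there is a copy of $L(\mathbb F_\infty)$ in $M$ that is free from $B$.*

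Neither theorem uses [O]. Combining Theorem B with [O] gives the following.

**Corollary C.** *The weak FC conjecture holds in $L(\mathbb F_r)$ for all $1<r\le\infty$. Its conclusion also holds in every free product of two Connes embeddable II$_1$ factors.*

### Method and credits

The starting point is Dykema's free subproduct [D02]. Adjoining an algebra freely under a projection of trace $t$ costs $t^2$ times its free dimension, and infinitely many such steps can be performed compatibly.

For Theorem A, this lets us place an infinite chain of finite Heisenberg groups inside a free group factor. The chain has a rigidity property that rules out a free complement. The angle estimate behind this rigidity is of the kind used by Ershov and Jaikin-Zapirain [EJ] to prove property (T). Infinite chains of finite groups also appear in Dunwoody's inaccessible group [Du].

For Theorem B, the same quadratic cost lets us encode an amenable subalgebra in a square-summable perturbation of a semicircular family. We then subtract a drift from a free Brownian motion. This step adapts Föllmer's entropy method [F], the matrix Brownian motion and free Lévy characterization ideas of Biane–Capitaine–Guionnet [BCG] (see also [Da]), and Lindeberg's replacement argument. We prove the versions we need.

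Throughout we use Connes' theorem that amenable algebras are hyperfinite [C]. If increasing finite-dimensional algebras $B_m$ generate a diffuse algebra, then the largest trace of a minimal projection of $B_m$ tends to $0$. To see this, approximate a fine partition of $1$ by a partition in $B_m$. We also use the standard identity

$$(N*_D D_1)*_{D_1}K=N*_D K\qquad(D\subset N,\quad D\subset D_1\subset K).\tag{1}$$

## 2. Free subproducts

Let $N$ be a II$_1$ factor and $p\in N$ a projection of trace $t$. The *free subproduct* $N*[t,Q]$ is generated by $N$ and a copy of $Q$ with unit $p$ that is free from $pNp$ for the normalized trace of the corner. It is a II$_1$ factor.

For a finite-dimensional algebra $D$, put $\delta(D)=\sum_i t_i^2$, where $t_i$ is the trace of a minimal projection in the $i$-th simple summand. The free dimensions we need are $\operatorname{fdim}D=1-\delta(D)$ and $\operatorname{fdim}L(\mathbb Z)=1$.

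**Theorem 2.1** (Dykema [D02, Proposition 3.4(D) and Theorem 3.8], with [D93]). *Let $N_0=L(\mathbb F_a)$, $1<a\le\infty$, and let $N_i=N_{i-1}*[t_i,Q_i]$, where each $Q_i$ is finite-dimensional or $L(\mathbb Z)$. The tracial inductive limit of the $N_i$ is isomorphic to $L(\mathbb F_{a+s})$, where $s=\sum_i t_i^2\operatorname{fdim}Q_i$.*

The next lemma is a variant of arguments in [D11].

**Lemma 2.2.** *Let $D\subset K$ be finite-dimensional, and let $D\subset N$ with $N$ a II$_1$ factor. The inclusion $N\subset N*_DK$ is a finite composition of free subproduct inclusions with $Q_i=\mathbb C^2$ or $L(\mathbb Z)$, and*
$$\sum_i t_i^2\operatorname{fdim}Q_i=\delta(D)-\delta(K).$$

*Proof.* We pass from $D$ to $K$ in finitely many steps of two kinds. First, split minimal projections in two until they are minimal in $K$. Then merge simple summands whose minimal projections are equivalent in $K$. By (1), it suffices to treat a single step.

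*Splitting.* Here $K=W^*(D,p')$, where $0<p'<p$ and $p$ is minimal in $D$. On the corner under $p$ we have $E_D(x)=\tau(x)\tau(p)^{-1}p$. So freeness over $D$ implies that $pNp$ and $pKp\cong\mathbb C^2$ are free. Hence $N*_DK=N*[\tau(p),pKp]$, and
$$\tau(p)^2\operatorname{fdim}(pKp)=\tau(p)^2-\tau(p')^2-\tau(p-p')^2=\delta(D)-\delta(K).$$

*Merging.* Here $K=W^*(D,v)$, where $p=v^*v$ and $q=vv^*$ are minimal projections in different summands of $D$. Choose $w\in N$ with $w^*w=p$ and $ww^*=q$, and put $u=w^*v$. Consider a word
$$a_0u^{\varepsilon_1}a_1\cdots u^{\varepsilon_k}a_k\qquad(k\ge1,\ \varepsilon_i=\pm1,\ a_i\in pNp)$$
in which $\tau(a_i)=0$ whenever $0<i<k$ and $\varepsilon_i\ne\varepsilon_{i+1}$.

Substitute $u=w^*v$. The letters $v,v^*$ lie in $K\ominus D$. Each coefficient between two consecutive such letters lies in $pNq$ or $qNp$, or is a trace-zero element of $pNp$ or $qNq$. In every case it lies in $N\ominus D$, so the word has trace zero.

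Thus $u$ is a Haar unitary of the corner, free from $pNp$. Therefore $N*_DK=N*[\tau(p),L(\mathbb Z)]$, and $\tau(p)^2=\delta(D)-\delta(K)$. ∎

## 3. A chain of Heisenberg groups

Let $q_0\ge2$ be a power of $2$. Choose finite fields $k_0\subset k_1\subset\cdots$ with $|k_m|=q_m=q_0^{2^m}$. Let $Y_m$ ($m\ge0$) and $Z_m$ ($m\ge1$) be copies of $(k_m,+)$, with elements written $y_m(a)$ and $z_m(b)$.

For $m\ge1$, let $\Gamma_m=k_{m-1}\times k_m\times k_m$ with multiplication
$$(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab').$$
Identify $y_{m-1}(a)=(a,0,0)$, $z_m(b)=(0,b,0)$ and $y_m(c)=(0,0,c)$. Then $Y_m$ is central in $\Gamma_m$. Since the characteristic is $2$,
$$z_m(b)\,y_{m-1}(a)=y_{m-1}(a)\,z_m(b)\,y_m(ab),\qquad g^4=1\quad(g\in\Gamma_m).\tag{2}$$

Put $H_0=\{1\}$ and
$$H_m=Z_1\times\cdots\times Z_m,\qquad C_m=H_m\times Y_m,\qquad K_m=H_{m-1}\times\Gamma_m.$$
The group $K_m$ contains $C_{m-1}$ and $C_m$, and they intersect in $H_{m-1}$. Define
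$$G=K_1*_{C_1}K_2*_{C_2}K_3*_{C_3}\cdots,\qquad H=\bigcup_mH_m\subset G.$$

Let $G_0=C_0$, $G_m=\langle K_1,\dots,K_m\rangle$ and $G^m=\langle K_{m+1},K_{m+2},\dots\rangle$. Then
$$G_{m+1}=G_m*_{C_m}K_{m+1},\qquad G=G_m*_{C_m}G^m,\qquad\bigcap_mG^m=H.\tag{3}$$
For the last equality, note first that $H\subset G^m$ for all $m$. Conversely, an element of the intersection belongs to some $G_m$. It therefore belongs to
$$(G_m\cap G^m)\cap(G_{m+1}\cap G^{m+1})=C_m\cap C_{m+1}=H_m.$$

The maps $K_m\to H_m$ given by $(h,(a,b,c))\mapsto hz_m(b)$ are homomorphisms that agree on the amalgamated subgroups. They define a retraction $\rho:G\to H$.

Put $\kappa=\prod_{m\ge0}(1-q_m^{-1})^{-1}<\infty$. The point of the next lemma is that its constant does not depend on $l$.

**Lemma 3.1.** *Let $\pi$ be a unitary representation of $G$, and let $\Pi_m$ be the projection onto the $Y_m$-invariant vectors. If $\xi$ is $H_l$-invariant, then*
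$$\|\xi-\Pi_l\xi\|^2\le\kappa\,\|\xi-\Pi_0\xi\|^2.$$

*Proof.* Fix $1\le m\le l$, and decompose $\xi=\sum_\chi\xi_\chi$ according to the characters of $Y_m=(k_m,+)$. The eigenspaces are $\Gamma_m$-invariant. Hence $\Pi_{m-1}$ preserves them, and each $\xi_\chi$ is $Z_m$-invariant.

Let $\chi\ne1$. By (2), the group $Z_m$ acts on $\pi(y_{m-1}(a))\xi_\chi$ through the character $b\mapsto\chi(ab)$. Since $k_m$ is a field, different $a\in k_{m-1}$ give different characters. These $q_{m-1}$ vectors are therefore orthogonal. Their average is $\Pi_{m-1}\xi_\chi$, so
$$\|\Pi_{m-1}\xi_\chi\|^2=q_{m-1}^{-1}\|\xi_\chi\|^2.$$
Consequently,
$$\|\xi-\Pi_{m-1}\xi\|^2\ge(1-q_{m-1}^{-1})\sum_{\chi\ne1}\|\xi_\chi\|^2=(1-q_{m-1}^{-1})\|\xi-\Pi_m\xi\|^2.$$
Combine these inequalities for $m=1,\dots,l$. ∎

## 4. Proof of Theorem A

For the MASA counterexample, one may take $d=1$, $\omega=1$ and $A=0$ below. The extra data serve only to realize an arbitrary $B$.

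### 4.1. The inclusion

By type decomposition and [C], we can write $B=M_d(B^\circ)\oplus A$. Here $B^\circ$ is one of $L^\infty[0,1]$, $R$ and $L^\infty[0,1]\,\bar\otimes\,R$, and $A$ is zero or diffuse amenable.

Each $Z_m$ has even dimension over the field with two elements. It therefore carries a bicharacter $((\alpha,\beta),(\alpha',\beta'))\mapsto(-1)^{\beta\cdot\alpha'}$ whose twisted group algebra is a full matrix algebra. According to the three possibilities for $B^\circ$, use this bicharacter for no $m$, for all $m$, or for even $m$. Use the trivial bicharacter for the remaining $m$.

The product is a bicharacter $\omega$ on $H$ with $L_\omega(H)\cong B^\circ$. Pull $\omega$ back to $G$ through $\rho$. The twisted group algebra $L_\omega(G)$ is generated by unitaries $u_g$ satisfying $u_gu_h=\pm u_{gh}$ and $\tau(u_g)=0$ for $g\ne1$.

For a subgroup $\Lambda\le G$, write $[\Lambda]=M_d(L_\omega(\Lambda))$. Then
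$$B=[H]\oplus A\ \subset\ T:=[G]\oplus A,$$
where the two summands of $T$ have the same weights as those of $B$. Choose increasing finite-dimensional algebras $A_m$ generating $A$, and set
$$B_m=[H_m]\oplus A_m,\qquad\mathcal C_m=[C_m]\oplus A_m,\qquad\mathcal K_m=[K_m]\oplus A_m,$$
$$T_m=[G_m]\oplus A_m,\qquad T^m=[G^m]\oplus A.$$
By (3),
$$T_{m+1}=T_m*_{\mathcal C_m}\mathcal K_{m+1},\qquad T=T_m*_{\mathcal C_m}T^m,\qquad\bigcap_mT^m=B.\tag{4}$$

Let $e=e_{11}\oplus0\in B_0$, and identify $eTe$ with $L_\omega(G)$. For a finite group $\Lambda$, a summand $M_j(\mathbb C)$ of $L_\omega(\Lambda)$ has minimal projections of trace $j/|\Lambda|$. Hence $\delta(L_\omega(\Lambda))=1/|\Lambda|$. Computing $\delta(A_m)$ with the trace of $T$, we get
$$\delta(\mathcal C_m)=\frac{\tau(e)^2}{|C_m|}+\delta(A_m),\qquad\delta(\mathcal K_m)=\frac{\tau(e)^2}{|K_m|}+\delta(A_m).$$
Therefore
$$s:=\sum_{m\ge0}\big(\delta(\mathcal C_m)-\delta(\mathcal K_{m+1})\big)\le\frac2{q_0}+\delta(A_0).$$
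We have $\delta(A_m)\to0$. By taking $q_0$ large and discarding initial terms of $(A_m)$, we arrange that $r-s>1$.

Embed $\mathcal C_0$ into $N=L(\mathbb F_{r-s})$, and define
$$M=N*_{\mathcal C_0}T,\qquad N_m=N*_{\mathcal C_0}T_m.$$
The algebras $N_m$ increase from $N_0=N$ and generate $M$. By (1) and (4),
$$N_{m+1}=N_m*_{\mathcal C_m}\mathcal K_{m+1},\qquad M=N_m*_{\mathcal C_m}T^m.\tag{5}$$
The first identity, Lemma 2.2 and Theorem 2.1 give $M\cong L(\mathbb F_r)$.

### 4.2. Maximal amenability

We use the following case of the main theorem of Boutonnet and Houdayer [BH]:

> If $D$ is finite-dimensional, $P\subset M_1*_DM_2$ is amenable, and $P\cap M_1$ is diffuse, then $P\subset M_1$.

Let $P\subset M$ be amenable with $P\cap B$ diffuse. Then $P\cap T^m$ is diffuse for every $m$. By (5), $P\subset T^m$ for every $m$. By (4), $P\subset B$. This proves part 1.

### 4.3. There is no free complement

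Suppose that $M\subset\widetilde M=B*Q$, with the two copies of $B$ identified. Put $P_l=B_l*Q$ and $E_l=E_{P_l}$. The algebras $P_l$ increase and generate $\widetilde M$. By (1), $P_l$ and $B$ are free over $B_l$.

Write $\tau_e$ and $\|\cdot\|_{2,e}$ for the normalized trace and $2$-norm of $e\widetilde Me$. Define
$$\varepsilon(l,m)=\frac1{q_m}\sum_{y\in Y_m}\|u_y-E_l(u_y)\|_{2,e}^2.$$
We estimate $\varepsilon(l,l)$ from above and from below.

*Upper bound.* Let $f_l$ be the Jones projection for $eP_le\subset e\widetilde Me$, viewed as a unit vector in the $L^2$-space of the basic construction. On this space, $\pi(g)=\operatorname{Ad}u_g$ is a unitary representation of $G$, because the signs cancel. The vector $f_l$ is $H_l$-invariant, and
$$\langle\pi(g)f_l,f_l\rangle=\|E_l(u_g)\|_{2,e}^2=1-\|u_g-E_l(u_g)\|_{2,e}^2.$$
Averaging over $Y_m$ gives $\|f_l-\Pi_mf_l\|^2=\varepsilon(l,m)$. Since $Y_0$ is a fixed finite set, Lemma 3.1 yields
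$$\varepsilon(l,l)\le\kappa\,\varepsilon(l,0)\longrightarrow0\qquad(l\to\infty).\tag{6}$$

*Lower bound.* Take $y\in Y_l\setminus\{1\}$ and $z\in Z_{l+1}\setminus\{1\}$, and put $x=E_l(u_y)$. Since $y,z\notin H_l$, we have $x\in P_l\ominus B_l$ and $u_z\in B\ominus B_l$. Freeness over $B_l$ gives
$$\tau_e\big((xu_z)^4\big)=0.$$
On the other hand, $y,z\in\Gamma_{l+1}$, so $(u_yu_z)^4=\pm e$ by (2). Since $\|x\|\le1$,
$$1=\big|\tau_e\big((u_yu_z)^4-(xu_z)^4\big)\big|\le4\|u_y-x\|_{2,e}.$$
Thus $\varepsilon(l,l)\ge(1-q_l^{-1})/16\ge1/32$ for every $l$. This contradicts (6) and proves Theorem A. ∎

**Remark.** In the MASA case one may instead take $N=L(C_0*\mathbb Z)$, which is an interpolated free group factor by [D93]. The counterexample is then the group inclusion $L(H)\subset L(G*\mathbb Z)$.

## 5. Encoding an amenable subalgebra

In this section and the next, $D$ is a Connes embeddable II$_1$ factor and
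$$M=D*W^*(x_1,x_2,\dots,s_1,s_2,\dots),$$
where the $x_i$ and $s_i$ form a free family of semicircular elements of variance $1$.

A *triangular perturbation* is a sequence $y_i=s_i+p_i$ such that:

* each $p_i$ is a self-adjoint element of the $*$-algebra generated algebraically by $D$, all the $x_j$, and $s_1,\dots,s_{i-1}$;
* the energy $\mathcal E=\frac12\sum_i\|p_i\|_2^2$ is finite.

We associate to it the algebra $L=W^*(D,y_1,y_2,\dots)$.

**Proposition 5.1.** *For every diffuse amenable $B\subset M$, there are a triangular perturbation and a unitary $w\in M$ with $wBw^*\subset L$.*

*Proof.* Choose a copy $B^0\subset D$ of $B$ and a trace-preserving isomorphism $\iota:B^0\to B$. Choose finite-dimensional algebras $\mathbb C=B_0\subset B_1\subset\cdots$ generating $B^0$, such that the minimal projections of $B_k$ have trace at most $16^{-k}$.

Let $E_k$ be the expectation onto $B_k'\cap M$. It is given by averaging over $\mathcal U(B_k)$, so $E_k(a)\in W^*(B_k,a)$. If $(f_j)$ is a partition of $1$ into minimal projections of $B_k$, freeness gives
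$$\|E_k(s_i)\|_2^2\le\Big\|\sum_jf_js_if_j\Big\|_2^2=\sum_j\tau(f_j)^2\le16^{-k}.\tag{7}$$

We construct indices $i_0<i_1<\cdots$, elements $y_{i_k}$, and unitaries $w_k\in M$ and $U_k\in W^*(D,y_{i_0},\dots,y_{i_{k-1}})$ such that
$$w_k\iota(b)w_k^*=U_kbU_k^*\qquad(b\in B_k).\tag{8}$$
Start with $w_0=U_0=1$, and suppose (8) holds for $k$.

Two trace-preserving embeddings of a finite-dimensional algebra into a II$_1$ factor are unitarily conjugate. So there is a unitary $v_k\in M$ with
$$v_kbv_k^*=U_k^*w_k\iota(b)w_k^*U_k\qquad(b\in B_{k+1}).$$
By (8), $v_k$ commutes with $B_k$. Write $v_k=\exp(\mathrm ia_k)$, where $a_k=a_k^*\in B_k'\cap M$ and $\|a_k\|\le\pi$.

Choose a self-adjoint polynomial $h_k$ in the $x_j$, the $s_j$ and elements of $D$, with $\|h_k-a_k\|_2\le2^{-k}$. Choose $i_k$ larger than all previously chosen indices and all indices occurring in $h_k$. Put
$$y_{i_k}=s_{i_k}+2^{-k}h_k,\qquad\tilde a_k=2^kE_k(y_{i_k}),\qquad\tilde v_k=\exp(\mathrm i\tilde a_k).$$
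By (7),
$$\|\tilde v_k-v_k\|_2\le\|\tilde a_k-a_k\|_2\le2^k4^{-k}+2^{-k}=2^{1-k}.$$
Set
$$U_{k+1}=U_k\tilde v_k,\qquad w_{k+1}=U_k\tilde v_kv_k^*U_k^*w_k.$$
Then (8) holds for $k+1$, and $\|w_{k+1}-w_k\|_2\le2^{1-k}$.

For the unused indices put $y_i=s_i$. The energy is finite because $\|h_k\|_2\le\pi+1$. The unitaries $w_k$ converge in $2$-norm to a unitary $w$. Passing to the limit in (8) gives $w\iota(b)w^*\in L$ for all $b\in\bigcup_kB_k$. ∎

## 6. A semicircular element free from $L$

Fix a triangular perturbation with energy $\mathcal E$ and algebra $L$.

Let $(e_i)$ be the Haar basis of $L^2([0,1];\mathbb R)$ in its usual order. For dyadic $t\in[0,1]$, put
$$X_t=\sum_i\langle1_{[0,t]},e_i\rangle x_i,\qquad\mathcal F_t=W^*(L,\ X_u:u\le t\text{ dyadic}).$$
Each sum is finite, and $(X_t)$ is a free Brownian motion at dyadic times. For $n$ a power of $2$, write $t_j=j/n$ and $\xi_j=\sqrt n\,(X_{t_j}-X_{t_{j-1}})$.

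The element $\xi_j$ need not be free from $\mathcal F_{t_{j-1}}$. The next lemma bounds the defect in first and second moments.

**Lemma 6.1.** (a) *For self-adjoint $g_j\in\mathcal F_{t_{j-1}}$,*
$$\Big|\sum_{j=1}^n\tau(g_j\xi_j)\Big|^2\le2\mathcal E\sum_{j=1}^n\|g_j\|_2^2.$$

(b) *For contractions $g_j,g_j'\in\mathcal F_{t_{j-1}}$,*
$$\sum_{j=1}^n\big|\tau(g_j\xi_jg_j'\xi_j)-\tau(g_j)\tau(g_j')\big|\le(4\mathcal E+1)\sqrt n.$$

*Proof.* By Kaplansky's theorem, we may assume that $g_j,g_j'$ are polynomials in elements of $D$, in $y_1,\dots,y_m$, and in finitely many $X_u$ with $u\le t_{j-1}$. Fix formal polynomials representing these elements and $p_1,\dots,p_m$. Choose them formally self-adjoint for the $p_i$, and for the $g_j$ in (a). Together with the $\xi_j$, they involve only a finite self-adjoint tuple $d$ from $D$ and finitely many $x_i$.

*The matrix model.* By Connes embeddability, there are uniformly bounded deterministic Hermitian $\nu\times\nu$ tuples $\mathbf d$ converging in moments to $d$ as $\nu\to\infty$. Let $\operatorname{tr}$ be the normalized trace. Let $\mathbf x_i,\mathbf s_i$ be independent GUE matrices, each with density proportional to $\exp(-\frac{\nu^2}2\operatorname{tr}Z^2)$, and let $\gamma$ be their joint law. Put
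$$\mathbf p_i=p_i(\mathbf d,\mathbf x,\mathbf s_1,\dots,\mathbf s_{i-1}),\qquad\mathbf y_i=\mathbf s_i+\mathbf p_i\qquad(i\le m).$$
Define $\mathbf X_u,\boldsymbol\xi_j,\mathbf g_j,\mathbf g_j'$ as functions of $(\mathbf x,\mathbf y)$ by the formulas defining $X_u,\xi_j,g_j,g_j'$.

By Voiculescu's asymptotic freeness theorem ([V]; [AGZ, Theorem 5.4.5]), the normalized trace of any polynomial in $(\mathbf d,\mathbf x,\mathbf s)$ converges, in expectation and in probability, to the corresponding trace in $M$.

*An entropy inequality.* Let $F=F_\nu$ be a real Borel function of polynomial growth with $\int e^F\,d\gamma\le1$. The triangular map $(\mathbf x,\mathbf s)\mapsto(\mathbf x,\mathbf y)$ is a bijection preserving Lebesgue measure. Hence
$$\mathbb E\exp\Big(F(\mathbf x,\mathbf y)-\frac{\nu^2}2\sum_{i\le m}\operatorname{tr}(\mathbf y_i^2-\mathbf s_i^2)\Big)=\int e^F\,d\gamma\le1.$$
Since $\mathbf s_i$ is centered and independent of $\mathbf p_i$, we have $\mathbb E\operatorname{tr}(\mathbf y_i^2-\mathbf s_i^2)=\mathbb E\operatorname{tr}\mathbf p_i^2$. Jensen's inequality therefore gives
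$$\limsup_{\nu\to\infty}\nu^{-2}\,\mathbb EF(\mathbf x,\mathbf y)\le\mathcal E.\tag{9}$$

In computing $\int e^F\,d\gamma$, the arguments $(\mathbf x,\mathbf y)$ of $F$ are independent GUE matrices. Under that law, $\nu\boldsymbol\xi_j$ is a standard Gaussian vector for the inner product $\operatorname{tr}(ZZ')$. It is independent of $\mathbf y$ and of the $\mathbf X_u$ with $u\le t_{j-1}$.

*Proof of (a).* For $\lambda\in\mathbb R$, take
$$F=\nu^2\sum_j\Big(\lambda\operatorname{tr}(\mathbf g_j\boldsymbol\xi_j)-\frac{\lambda^2}2\operatorname{tr}\mathbf g_j^2\Big).$$
Successive conditioning gives $\int e^F\,d\gamma=1$. By (9),
$$\lambda\sum_j\tau(g_j\xi_j)\le\mathcal E+\frac{\lambda^2}2\sum_j\|g_j\|_2^2.$$
This holds for all real $\lambda$, which proves (a).

*Proof of (b).* Multiply each $g_j$ by a scalar of modulus one so that the $j$-th difference in (b) is nonnegative.

For fixed matrix contractions $G,G'$, consider the real quadratic form $Z\mapsto\operatorname{Re}\operatorname{tr}(GZG'Z)$ on Hermitian matrices. Its eigenvalues $\alpha_1,\dots,\alpha_{\nu^2}$ lie in $[-1,1]$. Its mean at a GUE matrix $Z$ is $\operatorname{Re}(\operatorname{tr}G\operatorname{tr}G')$. Diagonalizing the form gives, for $0<\lambda\le1/4$,
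$$\log\mathbb E\exp\Big(\lambda\nu^2\operatorname{Re}\big(\operatorname{tr}(GZG'Z)-\operatorname{tr}G\operatorname{tr}G'\big)\Big)
=\sum_i\Big(-\tfrac12\log(1-2\lambda\alpha_i)-\lambda\alpha_i\Big)\le2\lambda^2\nu^2.$$

Let $G_j,G_j'$ be obtained from $\mathbf g_j,\mathbf g_j'$ by truncating their singular values at $1$. By successive conditioning, (9) applies to
$$F=\lambda\nu^2\sum_j\operatorname{Re}\big(\operatorname{tr}(G_j\boldsymbol\xi_jG_j'\boldsymbol\xi_j)-\operatorname{tr}G_j\operatorname{tr}G_j'\big)-2\lambda^2n\nu^2.$$

The truncation does not affect the limit of $\nu^{-2}\mathbb EF$. Indeed, the expected spectral measure of $\mathbf g_j^*\mathbf g_j$ converges in all moments to a measure on $[0,1]$. Thus $\mathbb E\operatorname{tr}|\mathbf g_j-G_j|^k\to0$ for every $k\ge1$, and likewise for $\mathbf g_j'$. Hölder's inequality then gives
$$\mathbb E\operatorname{tr}(G_j\boldsymbol\xi_jG_j'\boldsymbol\xi_j)\to\tau(g_j\xi_jg_j'\xi_j).$$
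Also, $\operatorname{tr}G_j\operatorname{tr}G_j'$ is bounded and converges in probability to $\tau(g_j)\tau(g_j')$.

By (9), the sum in (b) is at most $\mathcal E/\lambda+2\lambda n$. Take $\lambda=1/(4\sqrt n)$. ∎

**Proposition 6.2.** *There is a semicircular element of variance $1$ in $M$ that is free from $L$.*

*Proof.* **Step 1: subtracting the drift.** Consider the adapted step functions $g=\sum_jg_j1_{(t_{j-1},t_j]}$, where $g_j=g_j^*\in\mathcal F_{t_{j-1}}$ and $n$ ranges over powers of $2$. Let $\mathcal H$ be their closure in the real Hilbert space $L^2([0,1];L^2(M)_{\rm sa})$. Write $\Delta_j$ for the increment over $[t_{j-1},t_j]$.

The functional $g\mapsto\sum_j\tau(g_j\Delta_jX)$ does not depend on the partition used to represent $g$. By Lemma 6.1(a), it has norm at most $\sqrt{2\mathcal E}$. It is therefore represented by some $b\in\mathcal H$. For dyadic $t$, put
$$S_t=X_t-\int_0^tb_u\,du.$$
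Then $S_t\in L^2(\mathcal F_t)_{\rm sa}$, since $b$ is a limit of adapted step functions. By the choice of $b$,
$$\tau(g\,\Delta_jS)=0\qquad(g\in\mathcal F_{t_{j-1}}).\tag{10}$$
Put $\beta_j=\int_{t_{j-1}}^{t_j}b_u\,du$, so that $\Delta_jS=\Delta_jX-\beta_j$. By Cauchy–Schwarz,
$$\sum_j\|\beta_j\|_2\le\|b\|_{\mathcal H},\qquad\sum_j\|\beta_j\|_2^2\le\frac{\|b\|_{\mathcal H}^2}n.\tag{11}$$
We will show that $S_1$ is the required element.

**Step 2: a comparison process.** Let $(\sigma_t)$ be a free Brownian motion, and put
$$\widehat M=M*W^*(\sigma),\qquad\widehat{\mathcal F}_t=W^*(\mathcal F_t,\ \sigma_u:0\le u\le1).$$
Then $E_M(\widehat{\mathcal F}_t)=\mathcal F_t$. Let $\eta_j$ be the supremum of $|\tau(g\xi_jg'\xi_j)-\tau(g)\tau(g')|$ over contractions $g,g'\in\widehat{\mathcal F}_{t_{j-1}}$. Apply Lemma 6.1(b) with $D$ replaced by the Connes embeddable factor $D*W^*(\sigma)$. This gives
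$$\sum_j\eta_j\le(4\mathcal E+1)\sqrt n.\tag{12}$$

**Step 3: a Taylor estimate.** Fix contractions $a_1,\dots,a_l\in L$ and real numbers $\theta_1,\dots,\theta_l$, and put $\Theta=\sum_i|\theta_i|$. For self-adjoint $T\in L^2(\widehat M)$, define
$$\Phi(T)=\tau\big(a_1e^{\mathrm i\theta_1T}\cdots a_le^{\mathrm i\theta_lT}\big).$$

For bounded self-adjoint arguments, Duhamel's formula expresses the derivative $\Phi^{(k)}(T)[V_1,\dots,V_k]$ as an integral of terms
$$\tau(g_1V_{\varpi(1)}\cdots g_kV_{\varpi(k)}).$$
Here $\varpi$ is a permutation, and each $g_i$ is a product of some of the $a$'s and unitaries $e^{\mathrm iuT}$. The integrating measure has total variation at most $\Theta^k$ and does not depend on $T$ or the $V_i$. In particular,
$$|\Phi''(T)[V,W]|\le\Theta^2\|V\|_2\|W\|_2,\qquad|\Phi'''(T)[V,V,V]|\le\Theta^3\|V\|^3.$$
Expanding first in $W$ at $T+V$, and then in $V$ at $T$, we obtain
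$$\begin{aligned}&\Big|\Phi(T+V+W)-\Phi(T)-\Phi'(T)[V+W]-\tfrac12\Phi''(T)[V,V]\Big|\\&\qquad\le\Theta^3\|V\|^3+\Theta^2\big(\|V\|_2\|W\|_2+\|W\|_2^2\big).\end{aligned}\tag{13}$$
We have $\|e^{\mathrm iuT}-e^{\mathrm iuT'}\|_2\le|u|\,\|T-T'\|_2$. Hence the integral formulas for the terms in (13), and (13) itself, extend by continuity to self-adjoint $T,W\in L^2(\widehat M)$, with $V$ still bounded.

**Step 4: replacing the increments.** Put $T_j=S_{t_{j-1}}+\sigma_1-\sigma_{t_j}$. Then
$$\Phi(S_1)-\Phi(\sigma_1)=\sum_{j=1}^n\big(\Phi(T_j+\Delta_jX-\beta_j)-\Phi(T_j+\Delta_j\sigma)\big).$$
The coefficients $g_i$ in the derivatives at $T_j$ are contractions in
$$\mathcal G_j=W^*(\mathcal F_{t_{j-1}},\,\sigma_1-\sigma_{t_j})\subset\widehat{\mathcal F}_{t_{j-1}}.$$

Let $g,g'\in\mathcal G_j$. By (10),
$$\tau(g\,\Delta_jS)=\tau(E_M(g)\,\Delta_jS)=0.$$
Since $\Delta_j\sigma$ is free from $\mathcal G_j$,
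$$\tau(g\,\Delta_j\sigma)=0,\qquad\tau(g\,\Delta_j\sigma\,g'\,\Delta_j\sigma)=\frac{\tau(g)\tau(g')}n.$$

Apply (13) at $T_j$ with $(V,W)=(\Delta_jX,-\beta_j)$ and with $(V,W)=(\Delta_j\sigma,0)$. Both first-order terms vanish, and the second-order terms differ by at most $\Theta^2\eta_j/n$. Since $\|\Delta_jX\|=\|\Delta_j\sigma\|=2/\sqrt n$,
$$|\Phi(S_1)-\Phi(\sigma_1)|\le\sum_{j=1}^n\left(\frac{\Theta^2\eta_j}n+\frac{16\Theta^3}{n^{3/2}}+\Theta^2\Big(\frac{\|\beta_j\|_2}{\sqrt n}+\|\beta_j\|_2^2\Big)\right).$$
By (11) and (12), the right side is $O(n^{-1/2})$. The left side does not depend on $n$, so $\Phi(S_1)=\Phi(\sigma_1)$.

Taking $l=1$ and $a_1=1$ shows that $S_1$ has the standard semicircle law. In particular it is bounded, so $S_1\in M$. The general case shows that $L$ has the same mixed moments with the unitaries $e^{\mathrm i\theta S_1}$ as with the unitaries $e^{\mathrm i\theta\sigma_1}$. The former span a weakly dense $*$-subalgebra of $W^*(S_1)$, and $\sigma_1$ is free from $L$. Hence $S_1$ is free from $L$. ∎

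## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Write $M=D*L(\mathbb F_\infty)$ with $D=N*L(\mathbb F_2)$. Free products preserve Connes embeddability, by asymptotic freeness, so §§5–6 apply. We may assume that $B$ is diffuse: enlarge each matrix summand $M_k(\mathbb C)$ of $B$ to $M_k(L^\infty[0,1])$ inside $M$.

Proposition 5.1 gives $wBw^*\subset L$, and Proposition 6.2 gives a semicircular element $S_1\in M$ free from $L$. The diffuse algebra $W^*(w^*S_1w)$ is then free from $B$, and it contains a Haar unitary $u$.

The algebras $u^kBu^{-k}$, $k\in\mathbb Z$, form a free family. If $v\in B$ is a Haar unitary, then the unitaries $u^kvu^{-k}$, $k\ge1$, generate a copy of $L(\mathbb F_\infty)$ free from $B$. ∎

*Proof of Corollary C.* By [O], $L(\mathbb F_r)\cong L(\mathbb F_\infty)$ for all $1<r\le\infty$. The first assertion follows from Theorem B.

For II$_1$ factors $N_1,N_2$, the compression formula of Dykema and Rădulescu [DR] gives
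$$(N_1*N_2)_{1/2}\cong(N_1)_{1/2}*(N_2)_{1/2}*L(\mathbb F_3),$$
$$(N_1*N_2*L(\mathbb F_\infty))_{1/2}\cong(N_1)_{1/2}*(N_2)_{1/2}*L(\mathbb F_\infty).$$
The right sides are isomorphic by [O]. Hence $N_1*N_2\cong N_1*N_2*L(\mathbb F_\infty)$, and Theorem B applies when $N_1$ and $N_2$ are Connes embeddable. ∎

## References

[AGZ] G. Anderson, A. Guionnet, O. Zeitouni, *An Introduction to Random Matrices*, Cambridge University Press, 2010.

[BCG] P. Biane, M. Capitaine, A. Guionnet, Large deviation bounds for matrix Brownian motion, *Invent. Math.* 152 (2003).

[BDH] N. Boschert, E. Davis, P. Hiatt, A class of freely complemented von Neumann subalgebras of $L\mathbb F_n$, arXiv:2411.05136.

[BDIP] R. Boutonnet, D. Drimbe, A. Ioana, S. Popa, Non-isomorphism of $A^{*n}$, $2\le n\le\infty$, for a non-separable abelian von Neumann algebra $A$, arXiv:2308.05671.

[BH] R. Boutonnet, C. Houdayer, Amenable absorption in amalgamated free product von Neumann algebras, *Kyoto J. Math.* 58 (2018); arXiv:1606.00808.

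[C] A. Connes, Classification of injective factors, *Ann. of Math.* 104 (1976).

[Da] Y. Dabrowski, A non-commutative path space approach to stationary free stochastic differential equations, arXiv:1006.4351.

[Du] M. J. Dunwoody, An inaccessible group, in *Geometric Group Theory*, Vol. 1, Cambridge University Press, 1993.

[D93] K. Dykema, Free products of hyperfinite von Neumann algebras and free dimension, *Duke Math. J.* 69 (1993).

[D02] K. Dykema, Free subproducts and free scaled products of II$_1$-factors, *J. Funct. Anal.* 194 (2002). Numbering follows arXiv:math/0105115.

[D11] K. Dykema, A description of amalgamated free products of finite von Neumann algebras over finite-dimensional subalgebras, *Bull. London Math. Soc.* 43 (2011).

[DR] K. Dykema, F. Rădulescu, Compressions of free products of von Neumann algebras, *Math. Ann.* 316 (2000).

[EJ] M. Ershov, A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, *Invent. Math.* 179 (2010).

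[F] H. Föllmer, Time reversal on Wiener space, in *Lecture Notes in Math.* 1158, Springer, 1986.

[HJK] B. Hayes, D. Jekel, S. Kunnawalkam Elayavalli, Consequences of the random matrix solution to the Peterson–Thom conjecture, *Anal. PDE* 18 (2025).

[O] OpenAI, An isomorphism of the free group factors, preprint, September 2026, github.com/openai/math.

[P83] S. Popa, Maximal injective subalgebras in factors associated with free groups, *Adv. Math.* 50 (1983).

[P95] S. Popa, Free-independent sequences in type II$_1$ factors and related problems, *Astérisque* 232 (1995).

[P21] S. Popa, Coarse decomposition of II$_1$ factors, *Duke Math. J.* 170 (2021).

[P23] S. Popa, lectures: *Are there any maximal amenable subalgebras in $L\mathbb F_n$ that are not freely complemented?* (UCSD, February 2023) and *Some remarks on the free group factors* (Paris, September 2023).

[S1] D. Shlyakhtenko, On the II$_1$ factors of Fuchsian groups, arXiv:2609.11074.

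[S2] D. Shlyakhtenko, On the isomorphism of semicircular algebras, arXiv:2610.19590.

[V] D. Voiculescu, Limit laws for random matrices and free products, *Invent. Math.* 104 (1991).
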